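\documentclass[12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\alph*),itemsep=0pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbf C}\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}\newcommand{\K}{\mathbf K}\newcommand{\PP}{\mathbf P}
\newcommand{\Am}{\mathcal A}\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Log}{Log}\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\Newt}{Newt}

\begin{document}
\title{Spines for amoebas in every dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We show that the amoeba of any $d$-dimensional variety of degree $D$ in $(\C^\times)^n$ lies within distance $\exp(C D^{d+1}\log D)$ of a realizable tropical variety of the same toric degree, where $C$ depends only on $n$. Such a spine can be chosen to be a deformation retract of a neighbourhood of the amoeba, of radius bounded in terms of $n$ and $D$. Exponential growth cannot be avoided: for $d\ge2$ and $n\ge d+3$ some amoebas are at distance $\exp(cD^{d/3})$ from every tropical variety of their toric degree.
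\end{abstract}

\section{Introduction}

The \emph{amoeba} $\Am(V)$ of a variety $V\subset(\C^\times)^n$, introduced in \cite{GKZ}, is its image under $\Log(z)=(\log|z_1|,\dots,\log|z_n|)$. The amoeba of a hypersurface retracts onto a tropical hypersurface with the same Newton polytope, the \emph{spine} of Passare and Rullg\aa rd \cite{PR}. Explicit bounds for the distance from such an amoeba to a tropical hypersurface are given in \cite{AKNR,For}. These results depend on having a single equation.

What a spine should be for other varieties was asked at the 2003 AIM workshop on amoebas \cite{AIM}. Mikhalkin and Rau \cite{MR} gave an answer for rational curves: the distance from the amoeba to a suitable tropical curve of the same degree is bounded in terms of the degree alone. In arbitrary dimension and codimension, the known comparisons with tropical varieties are asymptotic. They describe one amoeba at infinity \cite{Ber,BG}, or the limit of a rescaled family or sequence \cite{Jon,IKMZ}.

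In this paper we construct spines for all varieties, with an explicit bound on the distance, and we extend the retraction theorem of Passare and Rullg\aa rd to thickened amoebas of any codimension. We also show that the distance can be exponential in a power of the degree, whereas for hypersurfaces it is polynomial. Our reference for tropical geometry is \cite{MS}.

\section{The main statements}

Let $\K=\C((t^\R))$ be the field of Hahn series. It is algebraically closed, and we give it the absolute value with $|t^a|=e^{-a}$ which is trivial on $\C$. A \emph{variety} is a non-empty reduced closed subvariety of pure dimension $d$ in $(\C^\times)^n$ or $(\K^\times)^n$. We embed the torus by
\[
z\mapsto \hat z=(z_1,\dots,z_n,z_1^{-1},\dots,z_n^{-1})
\]
into the affine chart $\{p_0=1\}$ of $\PP^{2n}$. The \emph{degree} and the \emph{Chow form} of a variety are those of its closure in $\PP^{2n}$. This degree lies between the degree in $\PP^n$ and $(n+1)^d$ times the latter, so the convention only affects constants. We write $\|\cdot\|$ for the maximum norm and $d_H$ for the associated Hausdorff distance. Unless stated otherwise, $D\ge2$, and $C,c$ denote positive constants which depend only on $n$ and may change from line to line.

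A \emph{tropical variety} $\Gamma\subset\R^n$ is a balanced rational polyhedral complex of pure dimension with positive integer weights, considered up to subdivision. Its \emph{toric degree} is the weighted recession fan $\rec\Gamma$, whose support is the union of the recession cones of all cells. For a variety $W$ over $\K$, the set $\Log(W)$ is the support of a tropical variety $\Trop(W)$. Such tropical varieties are called \emph{realizable}. The \emph{toric degree} of a complex variety $V$ is the weighted fan $\Delta(V)=\Trop(V_\K)$.

\paragraph{Tropical spines}
We want the weights of a spine to count the sheets of $V$. Let $I\subset\{1,\dots,n\}$ have $d$ elements, and denote by $V_z$ the fibre of $V$ over $z\in(\C^\times)^I$. For $x\in\R^n$ and $s\ge0$ put
\[
b_I^V(x,s)=\int_{\Log z=x_I}\ \sum_{p\in V_z}\big(s-\|\Log p-x\|\big)_+\,dz,
\qquad
b_I^\Gamma(x,s)=\sum_{\substack{y\in\Gamma\\ y_I=x_I}}m(y)\big(s-\|y-x\|\big)_+ .
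\]
Here $dz$ is the invariant probability measure, and $m(y)$ is the tropical intersection multiplicity of $\Gamma$ with the affine subspace $\{y_I=x_I\}$. The second sum is used only for \emph{general} $x_I$, that is, outside finitely many hyperplanes, so that the intersection is transversal.

A tropical variety $\Gamma$ is an \emph{$\epsilon$-spine} of $V$ if
\begin{enumerate}
\item $\rec\Gamma=\Delta(V)$;
\item $d_H(\Am(V),\Gamma)\le\epsilon$;
\item $|b_I^V(x,s)-b_I^\Gamma(x,s)|\le\epsilon$ for all $I$, all $s\ge0$ and all $x$ with $x_I$ general.
\end{enumerate}

\begin{theorem}\label{main}
Every variety $V\subset(\C^\times)^n$ of dimension $d$ and degree at most $D$ has a realizable $\epsilon$-spine with
\[
\epsilon=\exp\big(C\,D^{d+1}\log D\big).
\]
\end{theorem}

The proof rests on the following comparison, in which the error is only linear.

\begin{theorem}\label{chow}
Let $V$ be a variety over $\C$ and $W$ a variety over $\K$, of dimension $d$ and degree at most $D$. Suppose that their Chow forms $\sum F_\alpha a^\alpha$ and $\sum G_\alpha a^\alpha$ involve the same monomials, and that $\big|\log|F_\alpha|-\log|G_\alpha|\big|\le\eta$ for each of these. Then $\Trop(W)$ is a $C(\eta+D)$-spine of $V$.
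\end{theorem}

\begin{remark}
Suppose that the Chow form of $V$ has integer coefficients bounded by $e^h$. Taking $W=V_\K$ gives $d_H(\Am(V),\Delta(V))\le C(h+D)$, an effective form of Bergman's theorem \cite{Ber}. For earlier work relating Chow forms to tropicalization, see \cite{Fin,Kat,Tri}.
\end{remark}

\begin{remark}
Let $V_m$ be varieties of bounded degree with spines $\Gamma_m$ as in Theorem~\ref{main}, and let $t_m\to\infty$. Then $\Am(V_m)/\log t_m$ and $\Gamma_m/\log t_m$ are at distance $O(1/\log t_m)$ on all of $\R^n$. So the study of tropical limits of amoebas reduces, in every dimension, to that of limits of realizable tropical varieties. For rational curves this reduction was made in \cite{MR}.
\end{remark}

\paragraph{Deformation retracts}
In higher codimension an amoeba need not retract onto a tropical variety of its toric degree. For the line $z\mapsto(z,z+1,z-2i)$ pictured in \cite{MR}, the map $\Log$ is an embedding. The amoeba is thus a sphere with four punctures, while tropical lines are trees. A bounded thickening removes this obstruction.

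\begin{theorem}\label{retract}
For every variety $V\subset(\C^\times)^n$ of degree at most $D$ there are a number $r\le\exp(D^C)$ and a realizable $r$-spine $\Gamma$ which is a strong deformation retract of the closed Euclidean $r$-neighbourhood of $\Am(V)$. Moreover, there is a proper continuous map $\phi\colon V\to\Gamma$ with $\|\phi-\Log\|\le r$.
\end{theorem}

\paragraph{The size of the constant}
The next theorem applies to all tropical varieties, realizable or not, and does not use condition (c).

\begin{theorem}\label{lower}
Let $d\ge2$ and $n\ge d+3$. For all large $D$ there is a smooth irreducible rational variety $V\subset(\C^\times)^n$ of dimension $d$ and degree at most $D$ such that
\[
d_H(\Am(V),\Gamma)>\exp\big(c\,D^{\max\{1,\,d/3\}}\big)
\]
for every tropical variety $\Gamma$ with $\rec\Gamma=\Delta(V)$.
\end{theorem}

In this range the optimal constant therefore lies between $\exp(cD^{d/3})$ and $\exp(CD^{d+1}\log D)$. We do not determine the exact exponent, and we prove no lower bound for curves or in codimension two. As in \cite{MR}, our spines depend on choices and need not lie inside the amoeba.

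\begin{remark}
Mikhalkin and Rau ask whether the Passare--Rullg\aa rd spine $S\subset\Am(V)$ of a hypersurface is itself at a universally bounded distance from $\Am(V)$. It is. If the equation has $\tau$ terms, then $\Am(V)$ lies within Euclidean distance $\log\tau$ of a union of $\binom\tau2$ hyperplanes \cite{AKNR}. Comparing volumes, we see that every cube of side $R>\sqrt n\,\tau^2\log\tau$ contains a point outside $\Am(V)$. Suppose that the cube of side $2R$ centred at $x$ misses $S$, and choose such a point in each of its $2^n$ orthants. These points lie in one component of $\R^n\setminus S$, hence in one component of $\R^n\setminus\Am(V)$ by \cite{PR}. That component is convex, so it contains $x$. Thus $d_H(\Am(V),S)\le\sqrt n\,\tau^2\log\tau$.
\end{remark}

\section{Slices of amoebas}

In this section $n$ and $d$ are arbitrary and all constants are explicit, since we will also apply the results to parameter spaces of large dimension. We combine coordinate projections, as in \cite{BG}, with averaging over tori, as in \cite{PR}.

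\paragraph{Slice forms}
Let $X$ be a variety over $\C$ or $\K$, and let $|I|=d$. For $z$ in a dense open subset of the torus with coordinates $I$, the fibre $X_z$ is finite, possibly empty, and the projection is \'etale along it. The coefficients of
\[
N_I(z,u_0,u)=\prod_{p\in X_z}\big(u_0+\langle u,\hat p\rangle\big),\qquad u=(u_1,\dots,u_{2n}),
\]
are rational functions of $z$. A \emph{slice form} of $X$ for $I$ is a polynomial $R=c(z,u)\,N_I$, where $c$ is a non-zero polynomial not involving $u_0$.

For a polynomial $R=\sum r_\alpha v^\alpha$ we write $R^{\tr}(y)=\max_\alpha(\log|r_\alpha|+\langle\alpha,y\rangle)$. For a slice form we put
\[
\beta_R(x,s)=R^{\tr}(x_I,s,-x,x)-R^{\tr}(x_I,0,-x,x).
\]
The linear form $\lambda_p=u_0+\langle u,\hat p\rangle$ satisfies $\lambda_p^{\tr}(s,-x,x)=\max\{s,\|\Log p-x\|\}$. Hence, for $s\ge0$,
\begin{equation}\label{tent}
\lambda_p^{\tr}(s,-x,x)-\lambda_p^{\tr}(0,-x,x)=\big(s-\|\Log p-x\|\big)_+ .
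\end{equation}

\begin{lemma}\label{nonarch}
Let $W$ be a variety over $\K$ with slice forms $S_I$, and let $\Gamma=\Trop(W)$.
\begin{enumerate}
\item If $x_I$ is general, then $b_I^\Gamma(x,s)=\beta_{S_I}(x,s)$.
\item Consider the hyperplanes in $\R^n$ on which two terms of one of the functions $S_I^{\tr}(x_I,0,-x,x)$ agree. Then $\Gamma$ is a union of faces of this arrangement.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $z_i=\gamma_it^{-x_i}$ for $i\in I$, with general $\gamma_i\in\C^\times$. Such points are Zariski dense, and no cancellation occurs when we substitute $z$ into $S_I$. By the lifting theorem for transversal intersections \cite[\S5.1]{OP}, the multiset $\Log(W_z)$ consists of the points $y\in\Gamma$ with $y_I=x_I$, each taken $m(y)$ times. Over $\K$ we have $(fg)^{\tr}=f^{\tr}+g^{\tr}$ by Gauss's lemma. So (a) follows from \eqref{tent}.

The functions $\beta_{S_I}$ are continuous. If $x\notin\Gamma$, then (a) shows that they all vanish at $(x,s)$ for small $s$. If $x$ lies in a facet which projects injectively to $\R^I$, then (a) gives $\beta_{S_I}(x,s)\ge s$. Thus $x\in\Gamma$ if and only if some $\beta_{S_I}(x,\cdot)$ has positive right derivative at $0$. This derivative is the largest exponent of $u_0$ among the terms which are maximal at $(x_I,0,-x,x)$. It is constant on each relatively open face of the arrangement.
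\end{proof}

\begin{lemma}\label{arch}
If $R$ is a slice form of degree at most $\delta$ of a complex variety $V$, then $|b_I^V-\beta_R|\le3\delta\log(5n)$.
\end{lemma}

\begin{proof}
For a polynomial $f$ let $f^{\mathrm{av}}(y)$ be the mean of $\log|f|$ over $\Log^{-1}(y)$. If $f$ has $\nu$ variables, Mahler's inequalities give $|f^{\mathrm{av}}-f^{\tr}|\le\deg f\cdot\log(\nu+1)$, see \cite[Lemma~1.1]{KPS}. So $\beta_R(x,s)$ differs by at most $2\delta\log(5n)$ from
\[
R^{\mathrm{av}}(x_I,s,-x,x)-R^{\mathrm{av}}(x_I,0,-x,x)
=\int\sum_{p\in V_z}\big(\lambda_p^{\mathrm{av}}(s,-x,x)-\lambda_p^{\mathrm{av}}(0,-x,x)\big)\,dz .
\]
The factor $c(z,u)$ has cancelled because it does not involve $u_0$. The sum has at most $\delta$ terms, and $0\le\lambda_p^{\mathrm{av}}-\lambda_p^{\tr}\le\log(2n+1)$ by Jensen's formula and the triangle inequality. Now apply \eqref{tent}.
\end{proof}

\begin{lemma}\label{distance}
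If $V$ and $\Gamma$ satisfy condition \textup{(c)} with constant $E$, then $d_H(\Am(V),\Gamma)\le2+(4n)^dE$.
\end{lemma}

\begin{proof}
Let $x$ be a general point of a facet which projects injectively to $\R^I$. For $s>E$ we have $b_I^V(x,s)\ge s-E>0$, so $\Am(V)$ has a point within distance $s$ of $x$. Such points $x$ are dense in $\Gamma$.

Conversely, let $a\in\Am(V)$. Use logarithmic coordinates, and take the Euclidean unit ball around a point of $V$ over $a$. The exponential map is injective on this ball. By Lelong's inequality, the part of $V$ in the ball has volume at least $\pi^d/d!$. By Wirtinger's theorem, this volume is the sum of the volumes of the projections to the spaces $\C^I$, counted with multiplicity (see \cite{Chi} for both facts). Therefore
\[
\frac{\pi^d}{d!}\le(2\pi)^d\sum_I\int_{\|\xi-a_I\|\le1}\ \int_{\Log z=\xi}\#\{p\in V_z:\|\Log p-a\|\le1\}\,dz\,d\xi .
\]
Since $d!\binom nd\le n^d$, the inner integral is at least $(4n)^{-d}$ for some $I$ and some general $\xi$. Let $x$ be obtained from $a$ by replacing $a_I$ with $\xi$. Then $b_I^V(x,s)\ge(4n)^{-d}(s-1)$. So $b_I^\Gamma(x,s)>0$ for $s>1+(4n)^dE$, and $\Gamma$ has a point within distance $s+1$ of $a$.
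\end{proof}

\begin{proposition}\label{compare}
Let $V$ over $\C$ and $W$ over $\K$ have dimension $d$. Suppose that for each $I$ they have slice forms $R_I$ and $S_I$ of degree at most $\delta$ with the same monomials, and that the logarithms of the absolute values of corresponding coefficients differ by at most $\eta$. Then $\Gamma=\Trop(W)$ is an $\epsilon$-spine of $V$ for
\[
\epsilon=2+(4n)^d\big(2\eta+3\delta\log(5n)\big).
\]
\end{proposition}

\begin{proof}
We have $|\beta_{R_I}-\beta_{S_I}|\le2\eta$. So conditions (b) and (c) follow from the three lemmas.

For (a), let $\lambda>0$. By Lemma~\ref{nonarch}, the function $b_I^{\lambda\Gamma}(x,s)=\lambda b_I^\Gamma(x/\lambda,s/\lambda)$ is given by the formula for $\beta_{S_I}$ with all tropical coefficients multiplied by $\lambda$. Letting $\lambda\to0$, with $x_I$ general, we see that $b_I^{\rec\Gamma}$ is given by the same formula with all tropical coefficients equal to zero. The polynomial $R_I$ is also a slice form of $V_\K$, and over $\K$ its coefficients have absolute value $1$. Hence $b_I^{\rec\Gamma}=b_I^{\Delta(V)}$ for all $I$. These functions determine a tropical variety with its weights, as one sees by taking $s$ small.
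\end{proof}

\paragraph{Chow forms}
Let $X$ have degree $D$ and closure $\bar X\subset\PP^{2n}$. Its Chow form $F(a_0,\dots,a_d)$ has degree $D$ in each of $d+1$ linear forms $a_k=(a_{k,0},\dots,a_{k,2n})$. It is the squarefree equation for the tuples of hyperplanes with a common point on $\bar X$. For fixed $a_1,\dots,a_d$, the form $F(\cdot,a_1,\dots,a_d)$ is either zero or, up to a scalar, the product of the linear forms $\langle a_0,p\rangle$, where $p$ runs through the zero-cycle cut out on $\bar X$ by $a_1,\dots,a_d$. See \cite[Chapter~3]{GKZ}.

\begin{proof}[Proof of Theorem~\ref{chow}]
Let $I=\{i_1,\dots,i_d\}$. In $F$ substitute $a_0=(u_0,u)$, and for $k\ge1$ substitute $a_{k,0}=-z_{i_k}$ and $a_{k,i_k}=1$. Call the remaining variables $v$. Distinct monomials stay distinct, by homogeneity. Let $F_0$ be the part of lowest total degree in $v$, and let $R_I$ be the coefficient of a monomial in $v$ occurring in $F_0$. We claim that $R_I$ is a slice form of $X$.

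The claim is algebraic and $\K$ is isomorphic to $\C$ as a field, so we may work over $\C$. Fix general $z$ and $v$, replace $v$ by $\tau v$, and let $\tau\to0$. For $\tau=0$ the hyperplanes $a_1,\dots,a_d$ cut the affine part of $\bar X$ transversally in $X_z$. Hence exactly one point of the zero-cycle converges to each point of $X_z$, and the other points go to the hyperplane $p_0=0$. Points of that hyperplane give linear forms without $u_0$. Thus $F_0=c(z,u,v)N_I$, and the claim follows.

Up to sign, the coefficients of $R_I$ are coefficients of $F$, and their selection depends only on the set of monomials of $F$. We make the same selection for $V$ and $W$, and apply Proposition~\ref{compare} with $\delta=(d+1)D$.
\end{proof}

\section{Spines of varieties}

By Theorem~\ref{chow}, it remains to move the point $\Log F$ to the tropicalization of the space of Chow forms. We do this by applying Proposition~\ref{compare} to that space.

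\paragraph{Varieties defined by small equations}
An integer polynomial has \emph{size at most $\delta$} if its degree is at most $\delta$ and the absolute values of its coefficients sum to at most $e^\delta$. In the next two statements $C$ is an absolute constant, $\delta\ge\max\{2,N\}$, and $Z\subset\C^N$ is an irreducible component, of dimension $k$, of the zero set of a family of polynomials of size at most $\delta$. The first statement is a routine elimination estimate; compare \cite{KPS}.

\begin{lemma}\label{relation}
If $g_0,\dots,g_k$ have size at most $\delta$, then $Q(g_0,\dots,g_k)$ vanishes on $Z$ for some non-zero integer polynomial $Q$ of size at most $\delta^{CN}$.
\end{lemma}

\begin{proof}
We may assume that the given equations are linearly independent, so that there are at most $(\delta+1)^N$ of them. We successively choose linear combinations $f_1,\dots,f_{N-k}$ of them such that the components of $\{f_1=\dots=f_i=0\}$ containing $Z$ have codimension $i$. By B\'ezout's inequality, each step has to avoid at most $\delta^N$ proper linear subspaces. So we can use integer coefficients between $0$ and $\delta^N$. The $f_i$ form a system of parameters of the local ring of $\C^N$ along $Z$.

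We look for an identity $P(f_1,\dots,f_{N-k},g_0,\dots,g_k)=0$ with $\deg P\le E=2(N+1)\delta^N$. This is a linear system with $U=\binom{E+N+1}{N+1}$ unknowns and at most
\[
\binom{\delta E+N}N\le\delta^N\binom{E+N}N\le U/2
\]
equations. Its coefficients are integers bounded by $A=(\delta^{3N}e^\delta)^E$. By Siegel's lemma it has a non-zero integer solution bounded by $UA$. This $P$ has size at most $\delta^{CN}$.

Write the identity as $\sum_\gamma Q_\gamma(g)f^\gamma=0$, and choose $\gamma$ of least total degree with $Q_\gamma\ne0$. A system of parameters is analytically independent: a homogeneous relation among its members has all coefficients in the maximal ideal \cite[Theorem~14.5]{Mat}. Absorbing the terms of higher degree into those of degree $|\gamma|$, we conclude that $Q_\gamma(g)$ vanishes on $Z$.
\end{proof}

\begin{proposition}\label{small}
Let $g=(g_1,\dots,g_M)$, with $M\le\delta$, consist of polynomials of size at most $\delta$ which do not vanish identically on $Z$. Let $Y$ be the closure of $g(Z)\cap(\C^\times)^M$ in $(\C^\times)^M$. Then
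\begin{enumerate}
\item every point of $\Am(Y)$ is within distance $\delta^{CN}$ of $\Delta(Y)$;
\item $\Delta(Y)$ is a union of faces of an arrangement of linear hyperplanes whose normals are integer vectors of norm at most $\delta^{CN}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z'$ and $Y'$ be the unions of the Galois conjugates of $Z$ and $Y$. Field automorphisms of $\C$ extend to isometries of $\K$, so $\Delta(Y')$ and $\Delta(Y)$ have the same support. Put $r=\dim Y\le N$. We show that $Y'$ has slice forms of size at most $\delta^{CN}$. Both claims then follow from Lemma~\ref{nonarch}(b) and from Proposition~\ref{compare} for the pair $Y'$, $Y'_\K$, since $(4M)^r\le\delta^{CN}$.

Let $|I|=r$. If $Y$ does not dominate $(\C^\times)^I$, take $R=1$. Otherwise let $\nu$ be the cardinality of a general fibre $Y'_z$. This fibre is contained in the image of $Z'\cap\{g_I=z\}$. That set has at most $\delta^{N+r}$ components, and each contributes at most one point. So $\nu\le\delta^{2N}$.

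Complete $g_I$ to a transcendence basis of $\C(Z)$ by $k-r$ coordinate functions. For each $j$, apply Lemma~\ref{relation} to this basis together with $g_j$. The added coordinates are algebraically independent over $\C(Y)$. Taking a coefficient with respect to them, we obtain a non-zero integer polynomial $Q_j(y_I,T)$ of size at most $\delta_1=\delta^{CN}$ with $Q_j(y_I,y_j)=0$ on $Y'$. We may assume that $T$ does not divide $Q_j$.

Let $c(y_I)$ be the product of the leading and constant coefficients, with respect to $T$, of all the $Q_j$. The functions $c\,y_j^{\pm1}$ on $Y'$ are integral over $\Z[y_I]$, and $N_I$ is defined over $\Q$. Hence $R=c^\nu N_I$ is an integer polynomial. If $z$ is general with $\|z\|\le\rho$, where $\rho\ge1$, and if $p\in Y'_z$, then Cauchy's bound for roots shows that $|c(z)|$ and $|c(z)p_j^{\pm1}|$ are at most $(e\rho)^{2M\delta_1}$. Therefore
\[
|R(z,u_0,u)|\le\big((2M+1)(e\rho)^{2M\delta_1}\|(u_0,u)\|\big)^\nu .
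\]
By continuity this holds for all $z$ with $\|z\|\le\rho$. So $R$ has size at most $\delta^{CN}$.
\end{proof}

\paragraph{A family of Chow forms}
Constants depend on $n$ again. Let $V$ have dimension $d$ and degree $D_0\le D$. The space $\mathcal F$ of forms of degree $D_0$ in each of $a_0,\dots,a_d$ has dimension $M\le D^C$. For $G\in\mathcal F$ and a vector $p$, put
\[
G_p=G(S_0p,\dots,S_dp),
\]
a polynomial in the entries of skew-symmetric matrices $S_k$. For $p\ne0$, we have $G_p=0$ if and only if $G$ vanishes on all tuples of hyperplanes through $p$. Let $p(a)=(\partial G/\partial a_{0,j})_{j=0,\dots,2n}$. The following conditions are a variant of the classical ones of Chow and van der Waerden \cite{CW}.
\begin{itemize}
\item[(A)] $G$ divides $\langle a_k,p(a)\rangle$ for $0\le k\le d$, all coefficients of $G_{p(a)}$, and $p_j(a)p_{n+j}(a)-p_0(a)^2$ for $1\le j\le n$.
\item[(B)] $G$ is squarefree, each of its irreducible factors involves $a_0$, and $G(e_0,a_1,\dots,a_d)\ne0$ as a polynomial, where $e_0=(1,0,\dots,0)$.
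\end{itemize}

\begin{lemma}\label{equations}
Over $\C$ or $\K$, a form $G\in\mathcal F$ is the Chow form of a variety if and only if it satisfies \textup{(A)} and \textup{(B)}.
\end{lemma}

\begin{proof}
Let $G$ be the Chow form of $X$. Then (B) holds, the last part because no component of $\bar X$ lies at infinity. If $G(a)=0$, the factorization of $G(\cdot,a_1,\dots,a_d)$ shows that $p(a)$ is zero or represents a point of $\bar X$ on all the $a_k$. So the polynomials in (A) vanish on $\{G=0\}$, and (A) holds.

Conversely, assume (A) and (B). Let $\bar X$ be the set of $p\in\PP^{2n}$ with $G_p=0$ and $p_jp_{n+j}=p_0^2$ for all $j$. Then $G$ vanishes on every tuple with a common point on $\bar X$. In particular $\dim\bar X\le d$. At a general point $a$ of any component of $\{G=0\}$ we have $p(a)\ne0$ by (B), and $p(a)$ is a point of $\bar X$ on all the $a_k$ by (A). Components of $\bar X$ of dimension less than $d$ account only for sets of tuples of codimension at least two. So $G$ is the Chow form of the $d$-dimensional part of $\bar X$. By (B), this part has no component at infinity.
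\end{proof}

We identify the forms having exactly the same monomials as the Chow form of $V$ with the points of a torus. Put $\epsilon_0=\exp(CD^{d+1}\log D)$.

\begin{proposition}\label{family}
There is an irreducible subvariety $Y$ of this torus, containing a Chow form $F$ of $V$, with the following properties.
\begin{enumerate}
\item The point $\Log F$ is within distance $\epsilon_0$ of $\Delta(Y)$.
\item $\Delta(Y)$ is a union of cones defined by linear inequalities with integer coefficients bounded by $\epsilon_0$.
\item Every $w\in\Delta(Y)$ equals $\Log G$ for the Chow form $G\in Y(\K)$ of some variety $W$ over $\K$.
\end{enumerate}
\end{proposition}

\begin{proof}
The polynomials in $\hat z$ of degree at most $(d+1)D_0$ restrict to a space of functions on $V$ of some dimension $H$. Chardin's bound for the Hilbert function of a reduced equidimensional variety \cite{Cha} gives
\[
H\le D_0\binom{(d+1)D_0+d}d\le CD^{d+1}.
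\]
Choose $H$ points of $V$ at which no non-zero function of this space vanishes simultaneously. Their images in $\C^{2n}$ form a point $P=(p^1,\dots,p^H)\in\C^N$, where $N=2nH$.

The coefficients of $G_p$ are linear in $G$ and have degree $(d+1)D_0$ in $p$. So if $G$ solves the linear system $G_{p^1}=\dots=G_{p^H}=0$, then $G_p=0$ for all $p\in\bar V$. This means that $G$ is a scalar multiple of the Chow form of $V$. The system therefore has rank $M-1$. Select $M-1$ independent equations. As functions of the $H$ points, their signed maximal minors define a map $g\colon\C^N\to\mathcal F$. Its coordinates have size at most $D^C$, and $F=g(P)$ is a Chow form of $V$.

For $G\ne0$, each divisibility in (A) says that a given form lies in the span of the products of $G$ with the monomials of a given degree. This is expressed by the vanishing of minors of order at most $D^C$. So (A) is given by equations of size at most $D^C$ in the coefficients of $G$. Consider the points of $\C^N$ at which $g$ satisfies these equations and $g_\alpha=0$ for all monomials $\alpha$ absent from $F$. Let $Z$ be a component of this set through $P$. Apply Proposition~\ref{small} to $Z$ and the remaining $g_\alpha$, with $\delta=D^C$. Since $N\le CD^{d+1}$, we obtain $Y$ together with (a) and (b).

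Condition (A) holds on $Y$. Condition (B) is Zariski open and holds at $F$. Since $Y$ is irreducible, the points of $Y(\K)$ over a given $w\in\Delta(Y)$ are Zariski dense \cite[Theorem~3.2.3]{MS}. One of them satisfies (B), and Lemma~\ref{equations} gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $w\in\Delta(Y)$ within distance $\epsilon_0$ of $\Log F$, and let $W$ be as in Proposition~\ref{family}(c). By Theorem~\ref{chow}, $\Trop(W)$ is a $C(\epsilon_0+D)$-spine of $V$.
\end{proof}

\begin{remark}
Spines can be found within any prescribed algebraic family. Let $\mathcal Y$ be a constructible set of Chow forms. Partition it into finitely many irreducible locally closed subsets of coordinate tori. For the closure $Y$ of each piece, Proposition~\ref{compare} gives $d_H(\Am(Y),\Delta(Y))<\infty$. As above, every member of $\mathcal Y$ then has an $\epsilon$-spine $\Trop(W)$ with $W$ in $\mathcal Y(\K)$, where $\epsilon$ depends only on $\mathcal Y$. For instance, linear spaces have spines which are tropical linear spaces, and rational curves have spines which are tropicalizations of rational curves, in agreement with \cite{MR}.
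\end{remark}

\section{Deformation retracts}

In this section $|\cdot|$ is the Euclidean norm, and $d_A$ is the Euclidean distance to a non-empty closed set $A$. We use the critical point theory of distance functions of Grove and Shiohama \cite{GS}, in the quantitative form of Chazal, Cohen-Steiner and Lieutier \cite{CCL}. Since our sets are not compact, we include the proof. Given $\mu>0$, call $x$ \emph{$\mu$-critical} for $A$ if the convex hull of its nearest points in $A$ comes within distance $\mu\,d_A(x)$ of $x$.

\begin{lemma}\label{flow}\leavevmode
\begin{enumerate}
\item If $x$ is $\mu$-critical, then $d_A(x')^2\le d_A(x)^2+2\mu\,d_A(x)|x'-x|+|x'-x|^2$ for all $x'$.
\item Suppose that no $x$ with $a<d_A(x)<b$ is $\mu$-critical, and let $0\le a\le r<b$. Then $\{d_A<b\}$ strongly deformation retracts onto $\{d_A\le r\}$, and each point $x$ moves by at most $d_A(x)/\mu$.
\end{enumerate}
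\end{lemma}

\begin{proof}
For (a), average the inequalities $d_A(x')^2\le|(x'-x)-(y-x)|^2$ over the nearest points $y$, with suitable convex weights.

For (b), at each $x$ with $a<d_A(x)<b$ there is a unit vector $v$ with $\langle v,y-x\rangle>\mu\,d_A(x)$ for all nearest points $y$. The same $v$ works near $x$. A partition of unity gives a smooth vector field of norm at most $1$ with this property, and $d_A$ decreases along it at rate at least $\mu$. Parametrize the trajectories by $d_A$. They depend continuously on the starting point, and their length between the levels $t$ and $t'$ is at most $|t-t'|/\mu$. So they extend continuously to the level $a$, and we stop them at the level $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{retract}]
We keep the notation of Proposition~\ref{family}. For $w\in\Delta(Y)$ let $\Gamma_w=\Trop(W)$, with $W$ as in part (c). The proof of Theorem~\ref{chow} and Lemma~\ref{nonarch}(b) show that $\Gamma_w$ is a union of faces of an arrangement of hyperplanes
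\[
\langle n_h,x\rangle=\lambda_h(w).
\]
Here the $n_h$ are non-zero integer vectors of norm at most $CD$, independent of $w$, and each $\lambda_h(w)$ is a difference of two coordinates of $w$. Every minimal linear dependence $\sum c_hn_h=0$, with coprime integers $c_h$, gives a \emph{circuit form} $\sum c_h\lambda_h$. Its coefficients are at most $D^C$ in absolute value.

\emph{Step 1: Separating scales.} Let $1\le\Lambda\le D^C$ be a number to be fixed later. We find $w\in\Delta(Y)$ and $D\le\eta\le\exp(D^C)$ such that $\|w-\Log F\|\le\eta$ and every circuit form $\lambda$ satisfies
\begin{equation}\label{gap}
\lambda(w)=0\quad\text{or}\quad|\lambda(w)|>\Lambda\eta .
\end{equation}
Start with $\eta=\epsilon_0+D$ and a point $w$ within $\eta$ of $\Log F$, lying in a cone $\sigma\subset\Delta(Y)$ as in Proposition~\ref{family}(b). If \eqref{gap} fails for $\lambda$, replace $\sigma$ by $\sigma\cap\{\lambda=0\}$. We use Hoffman's bound \cite[Theorem~10.5]{Sch}: if a point violates the inequalities of a cone in $\R^M$ by at most $\theta$, and these have integer coefficients bounded by $A$, then it is within distance $M\cdot M!\,A^M\theta$ of the cone. So we can move $w$ into the new cone at the cost of multiplying $\eta$ by $\exp(D^C)$. The dimension of $\sigma$ drops each time, so the process stops after at most $M\le D^C$ steps.

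Put $\Gamma=\Gamma_w$. By Theorem~\ref{chow}, it is an $\epsilon$-spine for $\epsilon=C_1\eta$, where $C_1$ depends only on $n$. We take $C_1$ so large that $\epsilon$ also bounds the Euclidean Hausdorff distance between $\Gamma$ and $\Am(V)$.

\emph{Step 2: $\Gamma$ is conical at small scales.} There is $1\le\kappa\le D^C$, independent of $\Lambda$ and $w$, with the following property. If $\rho\le\Lambda\eta/\kappa$, then the hyperplanes within distance $\rho$ of a point $x$ have a common point within distance $\kappa\rho$ of $x$. Indeed, a circuit form of these hyperplanes has the value $\sum c_h(\lambda_h(w)-\langle n_h,x\rangle)$, of absolute value at most $\kappa\rho$. It vanishes by \eqref{gap}. So the equations are consistent, and Cramer's rule gives a solution near $x$.

Put $L=\kappa(3\kappa)^n$, $s=L^{-2}$ and $\rho^*=\Lambda\eta/(3\kappa^2(3\kappa)^n)$. We claim that for every $x$ with $0<\rho=d_\Gamma(x)\le\rho^*$ there is a point $x'$ with
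\begin{equation}\label{cone}
|x'-x|\le\rho/L\qquad\text{and}\qquad d_\Gamma(x')\ge(1+s)\rho .
\end{equation}
For $0\le i\le n+1$, let $B_i$ be the closed ball of radius $(3\kappa)^i\rho$ around $x$, and let $E_i$ be the intersection of the hyperplanes meeting $B_i$. The $E_i$ are non-empty nested affine spaces, so $E_i=E_{i+1}$ for some $i\le n$. Choose $a\in E_i$ with $|x-a|\le\kappa(3\kappa)^i\rho$. All hyperplanes meeting $B_{i+1}$ contain $a$. Hence $\Gamma\cap B_{i+1}$ is star-shaped with respect to $a$.

Put $x'=x+s(x-a)$. If $y\in\Gamma$ had $|y-x'|<(1+s)\rho$, then $y$ would lie in $B_{i+1}$. The point $a+(y-a)/(1+s)$ would then belong to $\Gamma$ and be at distance less than $\rho$ from $x$. This is impossible, and \eqref{cone} follows.

\emph{Step 3: The retraction.} Put $\mu=1/(8L)$ and $r=10L^2\epsilon$. Choose $\Lambda$ so that $\rho^*=4r$; this choice does not depend on $\eta$. Let $(A,\theta)$ be either $(\Gamma,0)$ or $(\Am(V),\epsilon)$. Suppose that $x$ is $\mu$-critical for $A$ and that $\rho=d_\Gamma(x)$ satisfies $\theta<\rho\le\rho^*$. Then $d_A(x)\le2\rho$, and Lemma~\ref{flow}(a) together with \eqref{cone} gives
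\[
\big((1+s)\rho-\theta\big)^2\le(\rho+\theta)^2+\tfrac32s\rho^2 .
\]
This implies $\rho\le8L^2\theta$. Consequently $\Gamma$ has no $\mu$-critical point with $0<d_\Gamma<2r$, and $\Am(V)$ has none with $9L^2\epsilon<d_{\Am(V)}<3r$.

Let $U=\{d_{\Am(V)}\le r\}$. We have
\[
\Gamma\subset U\subset\{d_\Gamma<2r\}\subset\{d_{\Am(V)}<3r\}.
\]
Lemma~\ref{flow}(b) provides a strong deformation retraction $H_t$ of the third set onto $\Gamma$, and a retraction $R$ of the fourth set onto $U$. Then $R\circ H_t|_U$ is a strong deformation retraction of $U$ onto $\Gamma$. Finally, $\phi=H_1\circ\Log$ is continuous and differs from $\Log$ by at most $\epsilon/\mu\le r$. It is proper because $\Log$ is.
\end{proof}

\section{Amoebas without close spines}

We construct three hypersurfaces with many approximate common points. Any tropical variety close to the amoeba of their graph yields three tropical hypersurfaces with actual common points. A chain of such incidences amplifies a small difference between complex and tropical lines. The hypersurfaces are glued as in Viro's patchworking \cite{Vir}. The amplification is by repeated squaring, a device familiar from point configurations \cite{GPS}.

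\begin{lemma}\label{project}
Let $\Gamma$ be a tropical variety and $\pi$ an integer linear map. Suppose that some linear function is negative on all non-zero points of $\rec\Gamma\cap\ker\pi$. Then $\pi(\Gamma)$ is the support of the push-forward $\pi_*\Gamma$.
\end{lemma}

\begin{proof}
Suppose not. Among the facets whose image is not contained in this support, choose one whose image has the largest dimension $\rho$. Then $\rho<\dim\Gamma$. Let $y$ be a general point of this image outside the support. Every cell meeting $\pi^{-1}(y)$ has an image of dimension at most $\rho$. Since $y$ is general, all these images have the same affine span and contain $y$ in their relative interior. So the fibre $\Gamma\cap\pi^{-1}(y)$ is locally a transversal slice of $\Gamma$, and is a tropical variety of dimension $\dim\Gamma-\rho>0$. Its recession fan is a non-zero, positively weighted, balanced fan in $\rec\Gamma\cap\ker\pi$. No linear function is negative on all non-zero points of such a fan.
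\end{proof}

A \emph{corner} of a tropical polynomial is a point where it is not differentiable.

\begin{lemma}\label{graph}
Let $\ell_1,\ell_2,\ell_3$ be non-zero polynomials of degree at most $\delta$ in $d$ variables, and let
\[
V=\{(z,w)\in(\C^\times)^{d+3}:w_j=\ell_j(z),\ j=1,2,3\}.
\]
Suppose that $\rec\Gamma=\Delta(V)$ and $d_H(\Am(V),\Gamma)\le\epsilon$. Then there are tropical polynomials $L_j$ with the same Newton polytopes as the $\ell_j$, and a constant $B$ depending only on $d,\delta,\epsilon$, such that
\begin{enumerate}
\item $|L_j-\ell_j^{\tr}|\le B$ on $\R^d$;
\item if $\log|\ell_j(z)|<\ell_j^{\tr}(\Log z)-2B$ for $j=1,2,3$, then $L_1,L_2,L_3$ have a common corner within distance $\epsilon$ of $\Log z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use coordinates $(x,y_1,y_2,y_3)$ on $\R^{d+3}$, and let $\pi_j(x,y)=(x,y_j)$. The points of $\Delta(V)$ with $x=0$ have all $y_i\le0$. By Lemma~\ref{project}, $\pi_j(\Gamma)$ is the support of the tropical hypersurface $\pi_{j*}\Gamma$. Its toric degree is $\pi_{j*}\Delta(V)$. By \cite{ST}, this is the toric degree of $\{w_j=\ell_j(z)\}$, onto which $V$ maps birationally. So $\pi_j(\Gamma)$ is the set of corners of $\max\{y_j,L_j(x)\}$, where $L_j$ has the Newton polytope of $\ell_j$. In other words, it consists of the graph of $L_j$ and of the points below the graph for which $x$ is a corner of $L_j$.

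Both $L_j$ and $\ell_j^{\tr}$ are $\delta$-Lipschitz. Put $B=(\delta+1)\epsilon+d\log(\delta+1)+1$. The point $(x,L_j(x))$ is within $\epsilon$ of a point $(\Log z,\log|\ell_j(z)|)$, which gives $L_j\le\ell_j^{\tr}+B$. By Cauchy's inequality, over every $x$ there is a point of $V$ with $\log|w_j|\ge\ell_j^{\tr}(x)-1$. A point of $\Gamma$ within $\epsilon$ of its image gives $\ell_j^{\tr}\le L_j+B$.

For (b), first let $z$ be such that no $\ell_j(z)$ vanishes. A point $(q,y)\in\Gamma$ within $\epsilon$ of the corresponding point of $\Am(V)$ has $y_j<\ell_j^{\tr}(q)-B\le L_j(q)$ for all $j$. So $q$ is a common corner. The general case follows by perturbing $z$ and passing to a limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
It suffices to treat $n=d+3$. For larger $n$ we take $V\times\{1\}$ and project, using Lemma~\ref{project}. Let $k$ be a large integer.

\emph{Step 1: A lattice path.} We need a self-avoiding path $g_{-h-1},\dots,g_{h+1}$ with unit steps in $\Z^d\cap[0,k]^d$, where $h\ge ck^d$. To each edge we must assign a coordinate which is constant on it, so that consecutive edges receive different coordinates. For $d\ge3$, take a path running back and forth through the grid. Each edge has at least two constant coordinates, so they can be assigned one after another. For $d=2$ we need a path which turns at every vertex. Denoting the steps right, left, up and down by $\mathsf{R,L,U,D}$, we take
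\[
\big((\mathsf{RURD})^l\,\mathsf{RURU}\,(\mathsf{LULD})^l\,\mathsf{LULU}\big)^l,\qquad l=\lfloor k/4\rfloor .
\]
For $1\le m\le h+1$ let $E_{\pm m}$ be the edge from $g_{\pm(m-1)}$ to $g_{\pm m}$, and let $\zeta_{\pm m}\in\{z_1,\dots,z_d\}$ be its assigned coordinate. Colour the edges alternately $1$ and $2$ along the path, and give the inner vertices colour $3$. We call the edges and the inner vertices \emph{pieces}. Pieces of the same colour are disjoint.

\emph{Step 2: The polynomials.} Put $\epsilon=2^{h-4}$ and $\theta=e^{5\epsilon}$. For $i=1,2,3$ and $1\le m\le h+1$ define
\[
a_{-1,i}=\theta^{\,i-2},\qquad a_{1,i}=a_{-1,i}+a_{-1,i}^2,\qquad a_{\pm m,i}=a_{\pm1,i}^{\,2^{m-1}} .
\]
For each $m$, the three numbers $\log a_{m,i}$ are at least $5\epsilon$ apart. To each piece $P$ we attach a polynomial $f_P$:
\[
f_{E_m}=\prod_{i=1}^3(\zeta_m-a_{m,i}),\qquad
f_{g_0}=\zeta_1-\zeta_{-1}-\zeta_{-1}^2,\qquad
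f_{g_{\pm m}}=\zeta_{\pm(m+1)}-\zeta_{\pm m}^2\quad(1\le m\le h).
\]
At each inner vertex $g$, with adjacent edges $E_m$ and $E_{m'}$, the polynomials $f_g$, $f_{E_m}$ and $f_{E_{m'}}$ have three common zeros $z^{g,i}$. They are given by $\zeta_m=a_{m,i}$ and $\zeta_{m'}=a_{m',i}$, with all other coordinates equal to $1$.

Let $c_P\in\frac12\Z^d$ be the midpoint of $P$. For a large real parameter $\Lambda$ put
\[
\ell_j(z)=\sum_{P\text{ of colour }j}e^{-4\Lambda|c_P|^2}\,z^{8c_P}\,f_P\big(e^{-\Lambda c_P}z\big),
\]
where $|\cdot|$ is the Euclidean norm and vectors act on $z$ coordinatewise. Different pieces contribute different monomials, because $8c_P\in4\Z^d$ and $\deg f_P\le3$. The $\ell_j$ have degree at most $8dk+3$. So the variety $V$ of Lemma~\ref{graph} has degree at most $Ck^{\min\{d,3\}}$: it is cut out by three equations, and also parametrized by polynomials, of degree $O(k)$. It is isomorphic to an open subset of $(\C^\times)^d$.

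We show that for large $\Lambda$ no $\Gamma$ with $\rec\Gamma=\Delta(V)$ is within distance $\epsilon$ of $\Am(V)$. Since $h\ge ck^d$, this proves the theorem. Suppose that such a $\Gamma$ exists, and let $L_j$ and $B$ be given by Lemma~\ref{graph}. Note that $B$ does not depend on $\Lambda$.

\emph{Step 3: Localization.} Let $g$ be a vertex of the path lying in a piece $P$ of colour $j$. Consider the term of $\ell_j^{\tr}$ which comes from a monomial $z^\beta$ of $f_{P'}$. At the point $\Lambda g$ it equals
\[
\Lambda\big(4|g|^2-4|g-c_{P'}|^2+\langle\beta,g-c_{P'}\rangle\big)+O(1).
\]
For $P'=P$ the scalar product vanishes and $|g-c_P|$ is $\frac12$ or $0$, according as $P$ is an edge or a vertex. For $P'\ne P$ the distance $\tau=|g-c_{P'}|$ satisfies $\tau>1$ in the first case and $\tau\ge1$ in the second. As the scalar product is at most $3\tau$, the inequality $-4\tau^2+3\tau<-4|g-c_P|^2$ shows that the terms of $P$ dominate. More precisely, there is $\gamma>0$ such that, for large $\Lambda$, the terms of $P$ exceed all others by $\gamma\Lambda$ on the ball of radius $2\gamma\Lambda$ around $\Lambda g$. This has two consequences.

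First, at $z=e^{\Lambda g}z^{g,i}$ the dominating summand of each $\ell_j$ vanishes. So for large $\Lambda$, Lemma~\ref{graph}(b) gives a common corner of the $L_j$ within $\epsilon$ of $\Lambda g+\Log z^{g,i}$.

Second, let $x$ range over a fixed bounded set, and suppose that a term of $L_j$ with exponent $\alpha$ is maximal at $\Lambda g+x$. By Lemma~\ref{graph}(a), for all $\|v\|\le\gamma\Lambda$ we have
\[
\langle\alpha,v\rangle\le L_j(\Lambda g+x+v)-L_j(\Lambda g+x)\le\max_{\beta\in\Newt(f_P)}\langle8c_P+\beta,v\rangle+2B .
\]
There are only finitely many possible $\alpha$, so for large $\Lambda$ this forces $\alpha\in8c_P+\Newt(f_P)$. Let $\Phi_P(x)$ be the maximum of the terms of $L_j$ with such exponents, evaluated at $\Lambda c_P+x$, minus $\langle8c_P,x\rangle$. It is a tropical polynomial with exponents in $\Newt(f_P)$. Since $g-c_P$ is orthogonal to $\Newt(f_P)$, the functions $L_j(\Lambda g+x)$ and $\Phi_P(x)$ differ by an affine function on our bounded set. If $P$ is an edge, the same $\Phi_P$ thus serves at both of its ends.

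Altogether, at each inner vertex $g$ the three functions $\Phi_g$, $\Phi_{E_m}$, $\Phi_{E_{m'}}$ have a common corner within $\epsilon$ of $\Log z^{g,i}$, for $i=1,2,3$.

\emph{Step 4: Amplification.} The function $\Phi_{E_m}$ is a tropical polynomial of degree at most three in one variable. It has a corner $\xi_{m,i}$ within $\epsilon$ of each $\log a_{m,i}$. These corners are distinct, so there are no others. Hence the $i$-th common corner at $g$ has the coordinates $\xi_{m,i}$ and $\xi_{m',i}$.

For $m\ge1$, the Newton polytope of $f_{g_{\pm m}}$ has only two lattice points. It follows that $\xi_{\pm(m+1),i}-2\xi_{\pm m,i}$ does not depend on $i$. So the errors $\Delta_{m,i}=\xi_{m,i}-\log a_{m,i}$ satisfy
\[
\Delta_{\pm(m+1),i}-\Delta_{\pm(m+1),i'}=2\,(\Delta_{\pm m,i}-\Delta_{\pm m,i'}).
\]
All errors are at most $\epsilon$ in absolute value, and therefore
\begin{equation}\label{tiny}
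|\Delta_{\pm1,i}-\Delta_{\pm1,i'}|\le2^{1-h}\epsilon=\tfrac18 .
\end{equation}

Finally consider $g_0$. Let $X,Y$ be the coordinates belonging to $\zeta_{-1},\zeta_1$, and put $u=2X-Y$ and $u'=X-Y$. Then $\Phi_{g_0}=Y+\max\{u+\alpha,u'+\alpha',\alpha''\}$ for some $\alpha,\alpha',\alpha''\in\R\cup\{-\infty\}$. Its set of corners is a union of two chains for the coordinatewise order on the $(u,u')$-plane. At the points $\Log z^{g_0,i}$ we have
\[
u=\log\frac{a_{-1,i}}{1+a_{-1,i}},\qquad u'=-\log(1+a_{-1,i}).
\]
When $i$ increases by one, $u$ increases and $u'$ decreases, each by at least $\log\frac32$. Passing to the corners $(\xi_{-1,i},\xi_{1,i})$ changes these differences by at most $\frac38<\log\frac32$, by \eqref{tiny}. So the three corners are pairwise incomparable, and cannot lie on two chains. This contradiction completes the proof.
\end{proof}

\end{document}
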